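# Borel's theorem for foliation jets of codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every formal foliation along a closed hypersurface is the Taylor expansion of a smooth foliation. For hypersurfaces, the successive extension classes of Bischoff, del Pino and Witte are therefore the only obstructions to realizing a foliation jet.

This follows from a lifting theorem: every homomorphism from a finitely presented group to the formal diffeomorphisms of the line lifts to germs of smooth diffeomorphisms. It settles the one-dimensional, finitely presented case of a conjecture of Cerveau and Garba Belko. The proof is a real summation procedure for arbitrary finite systems of composition equations.

## 1. Introduction

Let $W\subset M$ be a closed connected hypersurface. Bischoff, del Pino and Witte [BPW] identified the Lie algebroids of $b^{k+1}$-type along $W$ with *$k$-th order foliations*, that is, $k$-jets of distributions tangent to $W$ and involutive to order $k$. They classified these by their holonomy $\pi_1(W)\to G_{k,1}$, where $G_{k,1}$ is the group of $k$-jets of diffeomorphisms of $(\mathbb R,0)$.

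Locally, such a jet always comes from a foliation. Globally it need not, and [BPW] finds the obstruction to raising its order by one: an *extension class* in a twisted second cohomology group of $W$.

**Definition 1.1.** A *formal foliation* along $W$ is a sequence $(F_k)$ of $k$-th order foliations, each extending the previous one.

Thus a jet extends to a formal foliation exactly when its successive extensions can be chosen so that no extension class is ever nonzero.

**Question 1.2.** Is this enough for the jet to come from a foliation?

We show that it is.

**Theorem A.** *Every formal foliation along $W$ is the Taylor expansion of a smooth foliation defined near $W$. In particular, a $k$-th order foliation is the $k$-jet of a foliation if and only if its holonomy lifts to the group $\widehat{\mathrm{Diff}}(\mathbb R,0)$ of formal diffeomorphisms.*

Cerveau and Garba Belko [CG] conjectured that every group of formal diffeomorphisms of $(\mathbb R^n,0)$ lifts to a group of smooth germs. Theorem A follows from this result.

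**Theorem B.** *Every homomorphism from a finitely presented group to $\widehat{\mathrm{Diff}}(\mathbb R,0)$ lifts to the group of germs of $C^\infty$ diffeomorphisms of $(\mathbb R,0)$.*

Borel's theorem lifts each generator, but the relations then hold only up to flat errors. The series may diverge, and there may be many more relations than generators. We remove the errors by working in the complex domain.

**Theorem C.** *Consider finitely many word equations whose coefficients are orientation preserving real analytic germs. Every solution in orientation preserving real formal diffeomorphisms is the asymptotic expansion of a solution that is holomorphic on a sector around the positive axis and real on that axis.*

### 1.1. Outline

Section 2 is algebraic. After adding unknowns, we show that any formal solution solves a square *causal* system, in which each unknown is expressed by values taken closer to the origin. All other relations hold identically in the remaining free parameters. Section 3 satisfies the relations up to exponentially small errors. Sections 4 and 5 improve the error through finitely many levels, keeping the solution real. Section 6 removes it.

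### 1.2. Relation to other work

Theorem B was known for surface groups, by Takens' conjugacy theorem. See [CG, Proposition 37 and Remarque 38], which also covers similar single relations, and [CCGS, Theorem C]. Formal neighbourhoods of leaves of singular foliations are classified in [FL].

Écalle and Vallet [EV] study particular composition equations. Écalle [E2] describes, through examples, a resummation programme for general ones. Summability theorems for difference equations are due to Braaksma and Faber [BF] and to Immink [I].

Several ideas below are borrowed. Critical variables and median summation are Écalle's [E1]. Quasi-functions and relative Watson lemmas come from [MR], and the domains used at the level $z\log z$ are modelled on those of [I]. Proposition 4.2 is a nonlinear form of non-characteristic deformation [KS]. Lemma 2.4 is in the spirit of Hughes [Hu], and Lemma 3.5 is the homogenization argument for standard bases.

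We make no claim about groups that are not finitely presented, or about higher codimension.

## 2. Causal systems

In this section we replace an arbitrary system of equations by a square one of a special form.

### 2.1. Words and operators

Throughout, $x=e^{-s}$, $z=e^s$ and $s=\sigma+i\tau$. In the coordinate $s$, orientation preserving formal diffeomorphisms form the group $G$ of real series $g=s+\sum_{n\ge0}t_n(g)x^n$. Let $\mathcal C$ be the subgroup of convergent series, and $G_k$ the normal subgroup of series $s+O(x^k)$. Then $t_k:G_k\to\mathbb R$ is a homomorphism with kernel $G_{k+1}$. We call $t_0(g)$ the *depth* of $g$.

Write $g>h$ if the leading coefficient of $g-h$ is positive. This total order is invariant on both sides. Two series are *close* if they agree to sufficiently high order.

A *word* is a composition of variables, coefficients in $G$, and their inverses. Once the variables have values, a word traces a path from $1$ in the Cayley graph, whose edges $(g,a)$ run from $g$ to $ag$. The *position* of this edge, and of the corresponding occurrence of $a^{\pm1}$, is $g$. An *equation* $\Theta$ is a difference of two words. It is a *relation* of any tuple at which it vanishes. Its linearization $d\Theta$ is a sum of operators $u\mapsto c\cdot(u\circ g)$, one for each occurrence of a variable, with $g$ its position.

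Put $\theta_k=-x^k\partial_s$, $\theta=\theta_0$ and $T_{k,t}=e^{-t\theta_k}$. Let $D_k$ be the ring of operators $\sum_{n\ge n_0}x^nP_n(\theta_k)$ with $P_n$ real polynomials. It is a Noetherian domain, being complete with Noetherian integral graded ring. Let
$$R_k=\bigoplus_{t\in\mathbb R}D_kT_{k,t}.$$
Its elements have the same form, with $P_n$ exponential polynomials whose exponents lie in one finite set. The sum is direct, as one sees by applying an operator to $x^q$ and comparing coefficients as functions of $q$.

The ring $R_k$ is a union of Noetherian domains, so it has a skew field of fractions. By Taylor's formula it contains composition with any element of $G_k$, and $R_{k+1}\subset D_k$. Put $E=\operatorname{Frac}D_0\subset\mathbb R(\theta)((x))$. To *truncate* an operator is to keep finitely many powers of $x$.

**Lemma 2.1.** *Let $\Phi(u,v)$ be $m$ relations of $(\hat u,\hat v)$, where $u=(u_1,\dots,u_m)$. Suppose $d_u\Phi$ is invertible over $\operatorname{Frac}R_0$. Then every $v$ close to $\hat v$ determines a unique solution $u(v)$ close to $\hat u$. Its coefficients are polynomials in those of $v$.*

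*Proof.* Choose a truncated matrix $A$ over $R_0$ with $A\,d_u\Phi=P_0(\theta)\cdot1+O(x)$ and $P_0\ne0$. It is invertible over $\operatorname{Frac}R_0$. Real exponential polynomials have finitely many real zeros, so $A$ is injective on series of high order.

Write $u=u_0+x^N\tilde u$ and $v=v_0+x^{2N}\tilde v$, where $u_0,v_0$ are the Taylor polynomials of order $3N$ and $\tilde u,\tilde v=O(x)$. For large $N$, the equation $A\Phi=0$ reads
$$\tilde u=P_0(\theta+N)^{-1}\,x\,\Xi(x,\tilde u,\tilde v).\tag{2.1}$$
Here $\Xi$ is a power series in $x$ whose coefficients are polynomials in translated derivatives of $\tilde u,\tilde v$. This is an $x$-adic contraction. ∎

A relation $\Theta$ *persists* if $\Theta(u(v),v)=0$ for all $v$ close to $\hat v$. Differentiating then gives
$$d\Theta=d_u\Theta\,(d_u\Phi)^{-1}\,d\Phi.\tag{2.2}$$

### 2.2. Causality

Consider a system $y_i=w_i(y)$ with a given solution. Each occurrence of $y_j$ in $w_i$ defines an arrow $i\to j$, *labelled* by its position. A path with successive labels $h_1,\dots,h_n$ has product $h_n\cdots h_1$.

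**Definition 2.2.** The system is *causal* if every cycle has product $>1$, and *normalized* if every label is $>1$. For $B\subset G$, let $\operatorname{cl}(B)$ be the set of components of solutions of causal systems with coefficients in $\langle\mathcal C,B\rangle$.

It suffices to check simple cycles, so causality survives passing to close values. Concatenating systems shows that $\operatorname{cl}(B)$ is a group and that $\operatorname{cl}\operatorname{cl}(B)=\operatorname{cl}(B)$.

**Lemma 2.3.** *A substitution $y_i=\tilde y_ic_i$ with $c_i\in\mathcal C$ normalizes any causal system.*

*Proof.* Choose $\delta>1$ so close to $1$ that the labels $\delta^{-1}h$ still satisfy the cycle condition. Let $c_i$ be the least product of these labels along a path from $i$, possibly empty. Then $c_i<c_jh$ for each arrow $i\to j$ labelled $h$. These inequalities survive replacing the $c_i$ by close polynomials. The new labels are $c_jhc_i^{-1}$. ∎

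Let $K=\mathbb R((x))[\theta]$, and let $K[G]$ be the crossed product, which maps to $R_0$. Let $\mathcal N\supset K[G]$ be the Malcev–Neumann ring of series with well ordered support. We use Neumann's lemma [N]: finitely many elements $>1$ generate a well ordered monoid, in which each element is the value of finitely many words.

**Lemma 2.4.** *Let $Q$ be a square matrix over $K[G]$ supported on elements $>1$. If its support lies in $G_k$, then $1-Q$ is invertible over $\operatorname{Frac}R_k$. If a polynomial expression in elements of $K[G]$ and entries of $(1-Q)^{-1}$ vanishes in $\mathcal N$, then it vanishes in $\operatorname{Frac}R_0$.*

*Proof.* Fix $j$ large, and consider only matrices whose support avoids $G_j$. Let $\mathcal P_k\subset\mathcal N\times\operatorname{Frac}R_k$ be generated by $K[G_k]$ and the entries of the inverses $(1-Q)^{-1}$ with $Q$ over $K[G_k]$. We show by downward induction that these inverses exist and that $\mathcal P_k\to\mathcal N$ is injective. This is trivial for $k=j$.

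Write $Q=Q_0+Q_+$, with $Q_0$ supported in $G_{k+1}$ and $Q_+$ supported where $t_k>0$. By induction, $1-Q_0$ is invertible over $\operatorname{Frac}D_k$. So $1-Q$ is invertible over the skew field of series $\sum e_tT_{k,t}$ with $e_t\in\operatorname{Frac}D_k$, and hence over its subfield $\operatorname{Frac}R_k$.

Expanding in powers of $Q_+$ writes each element of $\mathcal P_k$ as $\sum\alpha_tT_{k,t}$ with $\alpha_t\in\mathcal P_{k+1}$, in both components at once. If the first component vanishes, so does the first component of each $\alpha_t$. Then each $\alpha_t=0$ by induction. ∎

In particular, Lemma 2.1 applies to causal systems.

### 2.3. Persistence of relations

**Proposition 2.5.** *Suppose no $\hat u_j$ lies in the closure of $B$ and the other $\hat u_i$. Let $\hat y$ solve a causal system with parameters $\hat u$ and coefficients in $\langle\mathcal C,B\rangle$. Then every relation of $(\hat y,\hat u)$ with such coefficients persists as $u$ varies.*

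*Proof.* Normalize the system. Let $\mathcal X$ be the smallest subgraph of the Cayley graph that contains the closed path of the relation and, with each $y_i$-edge, the path $w_i$ having the same endpoints.

Substitute these paths for $y$-edges repeatedly. By Neumann's lemma, the positions of the $u$-edges of $\mathcal X$ are well ordered, and each $u$-edge arises from a given edge in finitely many ways. So a closed path $c$ in $\mathcal X$ has, after complete substitution, a signed multiplicity $n_e(c)$ at each $u$-edge $e$. Call $e$ *essential* if some $n_e(c)\neq0$.

If no edge is essential, call every $u$-edge *early*. Otherwise choose a parameter $u$ that has an essential edge, and regard the other parameters as coefficients. Let $e_0$ be the first essential $u$-edge, with position $g_0$. Call a $u$-edge early if its position is $<g_0$.

*A hybrid system.* Define the *state* of a $y$-edge at position $g$ as the set of pairs $(\pi,f)$ with $fh_\pi g<g_0$. Here $\pi$ is a string of labels with product $h_\pi$, and $f$ is the position of an occurrence of $u$ in some $w_i$. If there is no essential edge, use a single state.

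For fixed $f$ and $g$, these strings are closed under deleting letters, so they form a regular language by Higman's lemma [Hi]. The positions of $y$-edges arise from finitely many by applying strings, and a regular language has finitely many residuals. So there are finitely many states. The state of an edge determines the states, and the earliness, of the edges substituted for it.

Introduce an unknown $y_{i,q}$ for each index $i$ and state $q$. Mark $y$-edges by these unknowns, early edges by a new parameter $u'$, and the other $u$-edges by $\hat u$. The substitution rules become a causal system for the $y_{i,q}$. At $u'=\hat u$ it is solved by $\hat y_i$.

*Claim: for $u'$ close to $\hat u$, the marks along any closed path $c$ of $\mathcal X$ have product $1$.*

Take $u'=\hat u+\epsilon\varphi$ with $\varphi$ of high order. Suppose the claim holds modulo $\epsilon^n$. Then each vertex $g$ has a well defined deformation $\tilde g$ modulo $\epsilon^n$, obtained by multiplying marks along any path to it.

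Put $\delta(h)=\partial_\epsilon h/h'$ and $h^\#v=(v\circ h)/h'$, so that $\delta(h_2h_1)=\delta(h_1)+h_1^\#\delta(h_2)$. By the hybrid equations, $\delta$ of the product along $c$ equals $S\,\delta(u')$ modulo $\epsilon^n$. The operator $S$ is an expression as in Lemma 2.4, with coefficients in $K[\epsilon]/(\epsilon^n)$, which we regard as matrices over $K$. Its expansion in $\mathcal N$ is
$$\sum_{e\text{ early}}n_e(c)\,\tilde g_e^{\#}=0,$$
where $g_e$ is the position of $e$. So $S=0$ over $\operatorname{Frac}R_0$.

The coefficients of $Sx^q$ are ratios of exponential polynomials in $q$. By (2.1) they have no poles at integers $q\ge N$, with $N$ independent of $c$ and $n$. They vanish for large $q$, hence for all $q\ge N$. So the claim holds modulo $\epsilon^{n+1}$. Dependence on $\epsilon$ is coefficientwise polynomial, and we may set $\epsilon=1$.

If no edge is essential, the claim is the proposition. Otherwise take $c$ with $n_{e_0}(c)\ne0$, and substitute until no remaining $y$-edge gives rise to $e_0$. Two cyclically consecutive crossings of $e_0$ have the same direction. Between them lies a path joining the endpoints of $e_0$ and avoiding $e_0$.

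By the claim, $\hat u$ equals the word read along this path. Adjoin this equation, treating $u$ as an unknown. A simple cycle through $u$ corresponds to a $u$-edge $e\ne e_0$ that is not early. At $u'=\hat u$ its product is $g_eg_0^{-1}>1$. So the enlarged system is causal for a polynomial $u'$ close to $\hat u$. This puts $\hat u$ in the closure of the other parameters and $B$, a contradiction. ∎

Choosing a minimal subtuple $\hat\xi$ whose closure contains a given tuple, we obtain the following.

**Corollary 2.6.** *Every finite tuple in $G$ is given by words, with coefficients in $\mathcal C$, in a tuple $(\hat\xi,\hat y)$ such that:*
- *$\hat y$ solves a normalized causal system $\Phi=y-w(y,\xi)=0$ with coefficients in $\mathcal C$;*
- *no $\hat\xi_j$ lies in the closure of the others, so that all relations persist as $\xi$ varies.*

Everything above also works inside $G_1$, with linearizations over $E$. Write $\operatorname{cl}_1$ for the resulting closure. Let $\Omega$ be the left $E$-vector space generated by symbols $dg$, for $g\in G_1$, subject to the linearizations of all relations with coefficients in $\mathcal C\cap G_1$.

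**Corollary 2.7.** *Let $U$ be a finite tuple in $G_1$, and $U''$ a minimal subtuple with $U\subset\operatorname{cl}_1(U'')$. Then $dU''$ is a basis of the span of $dU$.*

*Proof.* It spans by Lemma 2.4. Next, $\operatorname{cl}_1$ has the exchange property. Indeed, suppose $u\in\operatorname{cl}_1(B,v)$ and $v\notin\operatorname{cl}_1(B,u)$. The relation expressing $u$ persists when $v$ is replaced by a close polynomial, so $u\in\operatorname{cl}_1(B)$.

A linear dependence among $dU''$ comes from finitely many relations. By exchange, $U''$ extends to an independent tuple whose closure contains all their letters. By Proposition 2.5 and (2.2), the dependence is a combination of linearized causal equations. No nonzero such combination involves only the parameters. ∎

## 3. Exponentially accurate solutions

Fix $(\hat\xi,\hat y)$ and $\Phi$ as in Corollary 2.6, and a finite set $\Theta\supset\Phi$ of relations with coefficients in $\mathcal C$. Composing the equations and the $\xi_i$ with translations, we arrange that all occurrences of variables have depth $\ge0$, and that those in $\Theta\setminus\Phi$ have positive depth.

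A *lift* of a series is a holomorphic function having it as asymptotic expansion when $\sigma\to\infty$. A *smooth lift* is a smooth function having this expansion together with its first derivatives. A function is *real* if $f(\bar s)=\overline{f(s)}$. Let $S_T=\{\sigma>\sigma_0,\ |\tau|<T\}$, where $\sigma_0$ may be increased at will, and let $\Sigma_a=\{|\arg(s-a)|<\pi/4\}$.

Fix real lifts $\xi$ on $\Sigma_1$ once and for all. They exist: multiply the term in $x^n$, for $n\ge1$, by $1-e^{-\epsilon_ns^{3/2}}$ with $\epsilon_n$ small. The goal of this section is the following.

**Proposition 3.1.** *There is $\kappa_0>0$ such that, for every $T$, some real smooth lift $y$ on $S_T$ satisfies $|\bar\partial y|+|\Theta(y,\xi)|=O(e^{-|z|^{\kappa_0}})$.*

### 3.1. Analytic preliminaries

**Lemma 3.2.** *If $|\bar\partial f|\le|e^{-\psi}|$ on an open subset of a half-strip, with $\psi$ holomorphic, then $f$ is within $C|ze^{-\psi}|$ of a holomorphic function. The latter is real if the data are.*

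*Proof.* Subtract $e^{s-\psi}$ times the Cauchy transform of $e^{\psi-s}\bar\partial f$. ∎

**Lemma 3.3.** *In Lemma 2.1, suppose the coefficients converge, and let $\Theta$ be finitely many persistent relations.*

1. *There is $c>0$ such that, for real lifts $v$ on $\Sigma_1$ and every $T$, some real lift $u$ on $S_T$ has $\Theta(u,v)=O(e^{-c\sigma^2})$.*
2. *If all letters lie in $G_1$, there is $\kappa>0$ such that, for lifts $v$ on a half-strip of width at most $1$, some lift $u$ on any narrower half-strip has $\Theta(u,v)=O(e^{-|z|^\kappa})$.*

*Proof.* We first realize $P_0(\theta+N)^{-1}$ on bounded holomorphic functions. In case (2), $P_0$ is a polynomial, and we use $(\theta+c)^{-1}f=\int_0^\infty e^{-ct}f(s+t)\,dt$.

In case (1), for large $N$ we have $|P_0(p+N)|\ge e^{-C(1+|p|)}$ when $|\arg(p+1)|\le3\pi/8$. Rotating the ray of integration continues $\int_{-1}^\infty e^{pt}P_0(p+N)^{-1}dp$ to the complement of $\Sigma_{-C'}$, where it is $O(e^{-\operatorname{Re}t})$. Integrating $f(s+t)$ against this kernel along $\partial\Sigma_{-C'}$ gives the inverse, by Laplace inversion. It maps $H^\infty(\Sigma_a)$ boundedly to $H^\infty(\Sigma_{a+C'})$.

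Replace the explicit $x$ in (2.1), and in $\Theta$, by $\varepsilon x$. Let $\tilde u_n$ be the $n$-th iterate starting from $0$. Then $\tilde u_{n+1}-\tilde u_n$ vanishes to order $n$ in $\varepsilon$.

So does $\Theta(\tilde u_n,\tilde v)$. Indeed, its lower coefficients are polynomial operators in $\tilde v$, and by persistence they vanish on formal series. On sums of exponentials $e^{-q_is}$ their symbols are ratios of exponential polynomials in the $q_i$. These vanish at positive integers, hence for all $q_i>0$. Such sums approximate $\tilde v$ uniformly, by Mergelyan's theorem in the variable $(s-s_1)^{-1}=\int_0^\infty e^{-q(s-s_1)}dq$ with $s_1\ll0$.

By Cauchy's estimates, $\Xi$ is bounded by $\rho^{-C}$ if its arguments are bounded by $1$ on discs of radius $\rho$ around the evaluation points and $|\varepsilon x|\le\rho^C$. In case (1), move the sector by a constant at each of the $n$ steps. In case (2), shrink the half-strip by $n^{-2}$ at each step. The iterates stay bounded by $1$ where $M_n|\varepsilon x|\le1$, with $M_n=C_Te^{Cn}$ and $M_n=n^C$ respectively. Schwarz's lemma in $\varepsilon$ gives, at $\varepsilon=1$,
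$$|\tilde u_{n+1}-\tilde u_n|+|\Theta(\tilde u_n,\tilde v)|\le C(M_n|x|)^n.$$
Patch the $\tilde u_n$ by a partition of unity in $\sigma$, with $n\approx\sigma/2C$ and $n\approx(|z|/e)^{1/C}$ respectively. Then apply Lemma 3.2. The same estimate gives the asymptotic expansion. ∎

Fix a translation group $\Lambda\subset\mathbb R$, generated by the depths of all letters. Write $T_\lambda=T_{0,\lambda}$ and $R=\bigoplus_{\lambda\in\Lambda}ET_\lambda$. Truncated elements of $R$ act on flat holomorphic functions, with $(\theta-c)^{-1}$ given by the integral above. Define
$$F^*(s)=\sup\{e^{N_0t}|F(s+t+t')| : t\ge0,\ |t'|\le|x|^\kappa\}.$$
We may decrease $\kappa$ and increase $N_0$ finitely many times.

We use the following consequence of Taylor's formula and Cauchy's estimates. Take a composition $Q$ of long truncations and of linearizations at lifts. If its formal counterpart is $\sum e_\lambda T_\lambda$ with $\operatorname{ord}_xe_\lambda\ge n_\lambda$, then for any prescribed $\epsilon>0$,
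$$|Qu|(s)\le C\sum_\lambda|x|^{n_\lambda-\epsilon}u^*(s+\lambda).\tag{3.1}$$
The set of $\lambda$ is finite and independent of the truncations. If $e_\lambda=0$, then $n_\lambda$ can be made as large as we like.

**Lemma 3.4.** *Let $\phi,\phi'$ be functions of $\sigma$ with derivatives at least $N_0$. Suppose that they and their derivatives are $O(|z|^{\kappa/4})$. Let $F=O(e^{-\phi})$ on a half-strip, with*
$$|F|\le C\sum_i|x|^{c_i}F^*(s+\lambda_i)+O(e^{-\phi'}).$$
*If $c_i\sigma+\psi(\sigma+\lambda_i)-\psi(\sigma)\to+\infty$ for all $i$ and for $\psi=\phi,\phi'$, then $F=O(e^{-\phi'})$ on narrower half-strips.*

*Proof.* We show $|F|\le C'e^{-\min(\phi+n,\phi')}$ by induction on $n$, losing width $\epsilon n^{-2}$ at step $n$. There is something to prove only where $\phi'-\phi\ge n$, and there $|x|^\kappa\ll n^{-2}$. For large $\sigma$ the hypothesis gains a factor $e$. The remaining bounded region is absorbed in $C'$. ∎

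### 3.2. Linear relations

For a variable $a$ and $\lambda\in\Lambda$, put
$$U_{a,\lambda}(s)=a(s+\lambda)-\lambda-t_0(a)\in G_1.$$
Each translate of a relation is a relation among the $U_{a,\lambda}$ with coefficients in $\mathcal C\cap G_1$. If there are $m$ variables, the pairs $(a,\lambda)$ index an $E$-basis of $R^m$. Let $\mathcal R\subset R^m$ be the left submodule of linear relations among the $dU_{a,\lambda}\in\Omega$. For a finite set $X$ of pairs, let $\mathcal R_X$ consist of the elements supported in $X$.

We use the valuations $v_a(\sum e_\lambda T_\lambda)=\min(\operatorname{ord}_xe_\lambda+2a\lambda)$ for $a>0$, and the depth $v_\infty=\min\{\lambda:e_\lambda\ne0\}$. Let $\Lambda_1\ni0$ be a finite symmetric generating set of $\Lambda$, and $\Lambda_d$ its $d$-fold sum.

**Lemma 3.5.** *For each of these valuations $v$, there are finitely many $\varrho_j\in\mathcal R$ with the following property. Each $\varrho\in\mathcal R$ supported in $\Lambda_d$ is a sum of terms $eT_\lambda\varrho_j$ that are supported in $\Lambda_d$ and have valuation at least $v(\varrho)$.*

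*Proof.* Let $\mathcal R_d$ be the finite-dimensional space of elements supported in $\Lambda_d$. Gaussian elimination with pivots of least valuation shows that their leading parts span a space of the same dimension over $\operatorname{gr}E$. (For $v_\infty$, give $E$ the trivial valuation.)

The direct sum of these spaces over $d$ is a submodule of a finitely generated module over the Noetherian skew polynomial ring $(\operatorname{gr}E)[Y_\lambda:\lambda\in\Lambda_1]$. Lift homogeneous generators to elements $\varrho_j$. In each degree, choose translates whose leading parts form a basis. They form a basis of $\mathcal R_d$ in which no cancellation occurs. ∎

**Lemma 3.6.** *After enlarging $y$, $\Phi$ and $\Theta$, the following hold.*

1. *The system $\Phi$ is causal, all occurrences have depth $\ge0$, and the depth zero part $L^0$ of $d_y\Phi$ is invertible over $E$.*
2. *Every finite set of pairs with $\lambda\ge0$ lies in another such set $X$ for which $\mathcal R_X$ is spanned by the rows of $T_\lambda\,d\Theta$, $\lambda\ge0$, whose words involve only pairs in $X$.*
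3. *Every $\varrho\in\mathcal R$ equals $\varrho_y(d_y\Phi)^{-1}d\Phi$, where $\varrho_y$ is its $y$-part.*

*Proof.* Apply Lemma 3.5 to $v_\infty$. Let $X_j$ be the support of $\varrho_j$, translated to have least depth $0$. Express the $U_{a,\lambda}$ with $(a,\lambda)\in X_j$ through a minimal subtuple, by a normalized causal system in $G_1$. Adjoin its unknowns to $y$ and its equations to $\Phi$. Adjoin to $\Theta$ these equations and those identifying each such $U_{a,\lambda}$ with its expression. By Corollary 2.7, the new linearizations span $\varrho_j$. The matrix $L^0$ is block triangular, so (1) follows from Lemma 2.4.

For (2), take all old pairs with $0\le\lambda\in\Lambda_d$, and call this set $X^0$. Add the unknowns attached to $X_j$, at depth $\lambda$, whenever $X_j+\lambda\subset X^0$. Their differentials are eliminated by their own equations, and Lemma 3.5 handles the rest.

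For (3), Corollary 2.7 shows that $\varrho$ is a combination of linearized relations involving finitely many further causal systems. Adjoin these, and apply Proposition 2.5 and (2.2). ∎

The next lemma turns linear identities between relations into inequalities.

**Lemma 3.7.** *Let $S$ be a matrix over $R$ of depth $\ge0$ with $S\,d_y\Theta=0$. There are $C,\kappa>0$ and a finite set $\Lambda'\subset[0,\infty)$ as follows. For any lift of $(\hat\xi,\hat y)$ on a half-strip of width at most $1$, there is a flat vector function $\Delta$, on any narrower half-strip, such that*
$$|\Delta|\le|x|\Delta^*+|z|^C\sum_{\lambda\in\Lambda'}\Theta^*(s+\lambda)+O(e^{-|z|^\kappa}),\tag{3.2}$$
$$|S\Theta|\le|x|^N\Delta^*+O(e^{-|z|^\kappa}).\tag{3.3}$$
*Here $N$ is arbitrary, provided $S$ is truncated far enough.*

*Proof.* By Lemma 3.6(3), $S\,d\Theta=0$. Choose $X$ as in Lemma 3.6(2), containing all pairs involved in $S\Theta$. Regard the corresponding $U=(U',U'')$ as independent variables, with $U''$ as in Corollary 2.7. The translates of $\Theta$ inside $X$ span $\mathcal R_X$. So some of them form a square system $\Theta_1$ with $d_{U'}\Theta_1$ invertible over $E$.

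By Proposition 2.5 in $G_1$ and the uniqueness in Lemma 2.1, all these translates persist along the solution of $\Theta_1$ as $U''$ varies. Lemma 3.3(2) gives lifts $\tilde U$ with $\tilde U''=U''$ at which they are $O(e^{-|z|^\kappa})$.

Put $\Delta=U-\tilde U$. For each translate, $\Theta(U)-\Theta(\tilde U)=\int_0^1d\Theta_{\tilde U+t\Delta}\,\Delta\,dt$. Apply a truncation of $(d_{U'}\Theta_1)^{-1}$, respectively of $S$, and use (3.1). ∎

For $S$ of arbitrary depth, the lemma applies after a translation.

### 3.3. Proof of Proposition 3.1

Call $b>0$ *attained* if, for every $T$, some real lift $y$ on $S_T$ has $\Theta=O(e^{-b\sigma^2})$. Small $b$ are attained by Lemma 3.3(1). Below, factors $e^{O(\sigma)}$ are absorbed by slightly decreasing such exponents. We use the domains $\mathcal D_n=\{\sigma>\sigma_n,\ |\tau|<T+1/n\}$, where $\sigma_n=(3/\kappa)\log n$ and $n\ge n_0$.

**Step 1: every $b$ is attained.** Suppose the supremum $a$ is finite. By Lemma 3.6(3) we may identify $\mathcal R$ with its $y$-part, which is generated by the rows of $d_y\Theta$. Add to these rows the elements of Lemma 3.5 for $v_a$. Scale the nonzero rows by monomials to have valuation $0$. This gives a matrix $L=J\,d_y\Theta$. Put $\Theta'=J\Theta$, with $J$ truncated; the components of $\Theta'$ include monomial multiples of those of $\Theta$.

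The subgroup $\{(n,\lambda):n+2a\lambda=0\}$ is trivial or cyclic. So the degree zero part of $\operatorname{gr}R$ is $\mathbb R(\theta)$ or a skew Laurent polynomial ring over it, hence a principal ideal domain. The leading rows $\bar L$ therefore generate a free module. Choose $A,B$ of valuation $\ge0$ such that the rows of $\bar A\bar L$ form a basis and $\bar L=\bar B\bar A\bar L$. By Lemma 3.5,
$$(1-BA-Q)L=0\qquad\text{for some }Q\text{ with }v_a(Q)>0.\tag{3.4}$$

Choose $\bar A'$ with $\bar A\bar L\bar A'$ a nonzero scalar matrix. For $b<a$ near $a$, a single monomial of this scalar has least $v_b$. Dividing by it, we get $ALA'=1-Q_1$ with $v_b(Q_1)>0$. Take $b<a<b'<2b$ so near $a$ that $v_b(Q),v_{b'}(Q)>0$. Start with a lift $y$ for $b$ on a wider strip.

We first correct $y$ to $y+A'u$ so that $A\Theta'=O(e^{-b'\sigma^2})$. Quadratic terms are small enough, so it suffices to solve $(1-Q_1)u=f$ modulo $O(e^{-2b\sigma^2})$. Here $f=-A\Theta'(y)$, and $Q_1$ now denotes the operator obtained by linearizing at $y$.

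Put $f_{n_0}=f$. Given $f_n$, multiply it by a cutoff equal to $0$ for $\sigma\le\sigma_n$ and to $1$ for $\sigma\ge\sigma_n+1$. Make the product holomorphic using the Cauchy kernel multiplied by $e^{b(s'^2-s^2)-2b(s-s')^2}$. This gives $u_n$ on the whole strip $|\tau|<T+1/n$. Put $f_{n+1}=Q_1u_n$.

By (3.1), $\sup_{\mathcal D_n}|e^{bs^2}f_n|=O(e^{-n})$. On a fixed narrower half-strip,
$$|u_n-f_n|\le Ce^{-n-b\sigma^2-2b(\sigma-\sigma_n-1)_+^2}.$$
So $u=\sum u_n$ is $O(e^{-b\sigma^2})$, and $(1-Q_1)u-f=\sum(u_n-f_n)=O(e^{-2b\sigma^2})$.

Now apply Lemma 3.7 to $S=(1-BA-Q)J$, on narrow strips covering $S_T$. Lemma 3.4, applied to (3.2) with $\phi=N_0\sigma$, gives $\Delta=O(e^{-b\sigma^2})$. Put $F=|\Theta'|+|x|^{C'}|\Delta|$, choosing first $C'$ and then $N$ large. By (3.2), (3.3) and the bound on $A\Theta'$, Lemma 3.4 applies to $F$ with $\phi=b\sigma^2$ and $\phi'=b'\sigma^2$. So exponents larger than $a$ are attained, a contradiction.

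**Step 2: solving $\Phi$.** Take $y$ for a large $b$, and let $A'$ be a truncation of $(L^0)^{-1}$. The linearization of $u\mapsto u-\Phi(y+A'u)$ consists of a term that is $O(x)$ and terms of positive depth. By (3.1), this map contracts by a factor $e$ from $\mathcal D_n$ to $\mathcal D_{n+1}$, in the norm $\sup|e^{bs^2}u|$.

Patch the iterates by a partition of unity in $\sigma$. We obtain a real smooth lift $y$ with $|\bar\partial y|+|\Phi|=O(e^{-|z|^{\kappa_1}})$, where $\kappa_1$ does not depend on $T$. Still $\Theta=O(e^{-b\sigma^2})$.

**Step 3: the other relations.** On narrow strips we may take $y$ holomorphic, by Lemma 3.2. Choose $B$ over $E$ such that the $y$-part of $d\Theta-B\,d\Phi$ has positive depth. By Lemma 3.6(3), so does its $\xi$-part. By Lemma 3.6(2) it equals $Q\,d\Theta$ with $Q$ of positive depth.

Apply Lemma 3.7 to this identity, and put $F=|\Theta|+|x|^{C+1}|\Delta|$. As before, $F=O(e^{-b\sigma^2})$, and now
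$$F\le|x|^{1/2}F^*+|z|^{C'}\sum_{\lambda>0}F^*(s+\lambda)+O(e^{-|z|^\kappa}).$$
The sum is finite, and $C'$ and $\kappa$ depend on neither $b$ nor $T$. For large $b$, Lemma 3.4 applies with $\phi'=|z|^{\kappa/5}$. ∎

We now discard the auxiliary unknowns of Lemma 3.6 and return to the original normalized system.

## 4. Propagation of accuracy

Let $L_k$ be obtained from $d_y\Phi$ by keeping the identity and the terms with labels in $G_k$. For $k\ge1$, Lemma 2.4 gives $L_k^{-1}=P^{-1}A=A'P'^{-1}$, with matrices $A,A'$ and nonzero scalars $P,P'$ over $R_k$. The *symbol* of a truncation $\sum x^nP_n(\theta_k)$ is $\sum x^nP_n(\zeta)$, where $\zeta=x^kp$.

### 4.1. Regular weights

Fix $0<\kappa\le k$, and put $\eta=\min(\kappa,1)/100$. All domains lie in a fixed half-strip.

**Definition 4.1.** A set of pairs $(s,p)$ is *regular* if, for some $C$, all long truncations and all large $\sigma$:

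- (R1) $|z|^{\kappa-\eta}\le|p|\le\min(|z|^{\kappa+\eta},C\sigma|z|^k)$;
- (R2) the symbols of $P$ and $P'$ have modulus at least $|z|^{-C}$;
- (R3) $\operatorname{Re}p(h(s)-s)\ge C'\sigma$ for each label $h\in G_1\setminus G_k$.

These must remain true when $s$ and $\log p$ move by $|z|^{-\eta}$. The constant $C'$ depends only on $C$, $\kappa$ and $\Phi$, and is fixed in the proof below.

A *weight* is a real function $\phi$ with local Lipschitz constant $O(|z|^{\kappa+\eta})$. Its *frequency* $p$ is given by $d\phi=\operatorname{Re}(p\,ds)$. Put $r_1=|z|^{-4\eta}$. A weight is *regular near* a set $\mathcal A$ if the convex hull of its frequencies on each disc $D(s,10r_1)$, $s\in\mathcal A$, lies in the regular set.

A *$\phi$-solution* of $\Phi$ is a smooth lift with $|\bar\partial y|+|\Phi(y)|\le e^{-\phi}$. Similarly, consider $L_1u=v$, with $v$ holomorphic and $L_1$ computed at a lift. A $\phi$-solution is a smooth $u$ with $|\bar\partial u|+|L_1u-v|\le e^{-\phi}$.

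**Proposition 4.2.** *Let $\phi_n$ be weights with $0\le\phi_{n+1}-\phi_n\le1$, equal to $\phi_\infty$ wherever $n\ge|z|^{\kappa+\eta}$. Suppose they are regular near $\mathcal A=\{\phi_0<\phi_\infty\}$, for one regular set, and that the above discs lie in the domain. The following hold up to factors $\exp O(|z|^{\kappa-\eta})$.*

1. *A $\phi_0$-solution of $L_1u=v$ is within $e^{-\phi_0}$ of a $\phi_\infty$-solution.*
2. *If $u$ is holomorphic, $|u|\le e^{-\phi_0}$ and $|L_1u|\le e^{-\phi_\infty}$, then $|u|\le e^{-\phi_\infty}$.*
3. *Suppose that $\sigma$ is large on $\mathcal A$, that $\phi_0\ge|z|^{\kappa-\eta}$, and that $\phi_n\circ h\ge\phi_n+|z|^{\kappa-\eta}$ for all labels $h$ of positive depth. Then (1) holds for $\Phi$, and preserves reality if the weights are symmetric.*

*In (1) and (2) the hypotheses are needed only for large $\sigma$.*

*Proof.* Mollify the weights at scale $r_1$. This preserves the inequalities between them and changes them by $O(|z|^{\kappa-3\eta})$. Their frequencies remain regular, and their Hessians are $O(|z|^{\kappa+5\eta})$. In (1) and (2), starting from a large $n$ and multiplying by a constant makes $\sigma$ large on $\mathcal A$.

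*The local inverse.* Let $\phi$ be one of the weights, and take a disc of radius $r=|z|^{-0.6\kappa}$ near $\mathcal A$. On it $\phi$ is affine up to $O(1)$, with frequency $p$. We measure holomorphic functions by $\sup e^{\phi}|u|$, and allow the disc to shrink by a constant factor.

Cauchy's estimates give $\theta_k=\zeta(1+O(|z|^{-0.3\kappa}))$. By (R1), polynomials in $\theta_k$ have norm $\sigma^{O(1)}$, and the $T_{k,t}$ have norm $|z|^{O(1)}$. So truncations of $A,A'$ have norm $|z|^{O(1)}$, with exponent independent of the truncation. The identities $AL_k=P$ and $L_kA'=P'$ hold up to $O(|z|^{-N})$ for any $N$.

By (R2) and Harnack's inequality, the symbol of $P$ varies by a bounded factor when $s$ and $\log p$ move by $|z|^{-2\eta}$. Taylor's formula in $\zeta$ then shows that $P$ acts as its symbol times $1+O(|z|^{-\eta})$. The same holds for $P'$. Finite Neumann series now give left and right inverses of $L_k$, modulo $O(|z|^{-N})$, of norm at most $|z|^{C_1}$.

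*Local solutions.* Call an occurrence *far* if its label $h$ is not in $G_k$. By (R3), or by the hypothesis in (3), we have $\phi\circ h\ge\phi+C'\sigma$ for these labels.

Let $y$ be a $\phi$-solution. By Lemma 3.2, replace it by a holomorphic function on the disc, and also near each far position. Freeze the far occurrences. This changes $\Phi$ by a factor $|z|^{O(1)-C'}$ times $e^{-\phi}$, at any function within $|z|^{O(1)}e^{-\phi}$ of $y$. The frozen equation has linearization $L_k$, and its quadratic terms are negligible.

The right inverse gives a better solution on each disc. The left inverse shows that neighbouring ones agree closely enough to be patched by a partition of unity. We obtain a constant $C_2$ such that the following hold, for any $N$, once $C'$ is large enough.

- (E) On a slightly smaller region, a $\phi$-solution $y$ is within $|z|^{C_2}e^{-\phi}$ of a $(\phi+N\sigma)$-solution $y^\sharp$.
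- (U) Two $(\phi+N\sigma)$-solutions within $|z|^{C_2+1}e^{-\phi}$ of each other are within $|z|^{C_2-N}e^{-\phi}$, on a slightly smaller region.

Fix $N=2C_2+2\kappa+2$, and then $C'$. The same statements hold for the linear equation. Making symmetric choices preserves reality.

*Iteration.* Let $\mathcal A_j$ be the $jr_1$-neighbourhood of $\mathcal A$. Apply (E) to $y$ on $\mathcal A_8$, and interpolate with $y$ outside. Call the result $y^1$. This costs a power of $|z|$, once.

Suppose that $y^n$ is a $\phi_n$-solution on $\mathcal A_7$, equals $y^1$ outside $\mathcal A_5$, and is within $e^{-\phi_0}$ of $y^1$. Form $(y^n)^\sharp$ on $\mathcal A_6$. By (U) for $\phi_0$, it is within $|z|^{C_2-N}e^{-\phi_0}$ of $y^1$. Interpolate between the two on $\mathcal A_5\setminus\mathcal A_4$, where all the weights agree. The result $y^{n+1}$ satisfies the hypotheses for $n+1$.

The $y^n$ are locally bounded with all derivatives, and a subsequential limit proves (1) and (3). For (2), the left inverse proves $|u|\le|z|^{C_2+1}e^{-\phi_n}$ by induction on $n$. ∎

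### 4.2. Levels

A *level* is a function $Z=z^\kappa$ with $\kappa>0$, or $Z=z^\kappa s$ with $\kappa$ a positive integer. We work where $|\kappa\tau|\le\pi/2+\epsilon$, and write frequencies as $p=\omega\,dZ/ds$.

**Lemma 4.3.** *Each level has a finite set $\mathrm{Sing}\subset(0,\infty)$ and an exponent $\gamma\in(0,1)$ such that the following sets of $\omega$ are regular, for $\epsilon$ small and $\beta_0$ large.*

1. *A complex neighbourhood of any compact subset of $(0,\infty)\setminus\mathrm{Sing}$. To it we may add $\{\operatorname{Re}\omega\in I,\ \sigma^{-1-\gamma}\le|\operatorname{Im}\omega|\le\epsilon/\sigma\}$, for any compact $I\subset(0,\infty)$.*
2. *The set $\{|\arg\omega|\le\epsilon,\ \beta_0\le|\omega|\le\epsilon\Pi\}$. Here $\Pi=\sigma$ if $Z$ is an integer power of $z$, and otherwise $\Pi=|Z|^\alpha$ for some $\alpha>0$.*

*There is a discrete set of exponents, containing the integers, such that for $Z=z^\kappa$ with $\kappa\notin\mathbb Z$ we may take any $\alpha\le\eta/2\kappa$ for which $(\kappa,\kappa+\kappa\alpha)$ avoids it.*

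*Proof.* Take $k=\lceil\kappa\rceil$, except in (2) for $Z=z^\kappa s$, where we take $k=\kappa+1$. Condition (R1) is clear.

A label in $G_1\setminus G_k$ has $h(s)-s\sim tx^j$ with $t>0$ and $1\le j\le\kappa$. The argument of $px^j$ is $\arg\omega+(\kappa-j)\tau+o(1)$, which stays away from $\pm\pi/2$. Its modulus is at least a positive power of $|z|$, except when $j=\kappa$. In that case it is at least $c\beta_0\sigma$, and $C$ below does not depend on $\beta_0$. This gives (R3). We check (R2) for $P$; the operator $P'$ is treated identically.

For $|x|\le|\zeta|\le\epsilon$, the symbol is a convergent power series in $(x,\zeta)$ times a power of $x$. The relevant part of its Newton polygon does not depend on the truncation. Between consecutive slopes, one monomial dominates. The slopes give the discrete set of exponents, and this proves (2) when $\Pi=|Z|^\alpha$.

If $Z=z^k$ and $\omega$ is as in (2), one term $\zeta^je^{-t\zeta}$ dominates the first coefficient $P_{n_0}$. The later coefficients contribute relatively $O(|x|e^{C|\zeta|}\sigma^C)$, which is small. This completes (2).

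For $Z=z^\kappa$ and $\omega$ in a compact subset of $\mathbb C^*$, the symbol is $x^m(F(\omega)+O(|x|^\delta))$, with $F$ a nonzero real exponential polynomial. Its finitely many positive zeros form $\mathrm{Sing}$, and (1) follows.

Finally, let $Z=z^ks$, so that $\zeta=\omega(ks+1)$. A term $x^nQ(\zeta)e^{-t\zeta}$, with $Q$ a polynomial, has modulus comparable to $\sigma^{\deg Q}e^{-(n+kt\operatorname{Re}\omega)\sigma}$. Finitely many $t$ occur, so one term dominates unless $\operatorname{Re}\omega$ is near one of finitely many values $a$. These form $\mathrm{Sing}$.

Near such an $a$, write $\zeta=kas+Y$. One term still dominates unless $Y-b\log\sigma$ is bounded, for one of finitely many real $b$. There the symbol is
$$x^m\sigma^{m'}\big(F(Y-b\log\sigma)+O(\sigma^{-\delta})\big),$$
with $F$ a nonzero exponential sum, and $\operatorname{Im}Y=k\sigma\operatorname{Im}\omega+O(\sigma^{-1}\log\sigma)$. On the second set in (1), we get $|F|\ge c\sigma^{-d\gamma}$, where $d$ bounds the multiplicities of the real zeros of $F$. Take $\gamma<\min(1,\delta/d)$. ∎

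## 5. Crossing a level

Fix a level $Z$, and put
$$\ell=\operatorname{Re}Z,\qquad\mu=|Z|/\sigma,\qquad\nu=|Z|/\sigma^{1+\gamma}.$$
The errors $\exp O(|z|^{\kappa-\eta})$ of Proposition 4.2 are $e^{o(\nu)}$.

**Definition 5.1.** The level is *reached* if, for some $c>0$, a real smooth lift $y$ on $\{\ell>-c\mu\}$ satisfies $|\bar\partial y|+|\Theta(y)|=O(e^{-c(\mu+\ell_+)})$.

By Proposition 3.1, the level $z^{\kappa_0}$ is reached. We assume that $Z$ is reached, and pass to a higher level.

### 5.1. Orders

Define a half-plane, its two edges, and two boundary regions:
$$H_C=\{\sigma>C,\ \ell>C\nu\},\qquad H_C^\pm=H_C\cap B_C^\pm,\qquad B_C^\pm=\{\sigma>C,\ |\ell|<\mu/C,\ \pm\tau>0\}.$$
Let $h$ be a position and $q=e^{\kappa t_0(h)}$. Direct calculation gives $\ell\circ h=q\ell+o(\nu)$ on $B_C^\pm$, and $\ell\circ h\sim q\ell$ on $H_C$. If $q>1$, then on $H_C$,
$$(\ell-C\nu)\circ h\ge q(\ell-C\nu)+c\nu/\sigma.\tag{5.1}$$

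The *order* of a holomorphic function on some $H_C$ is the supremum of the $\beta$ for which it is $O(e^{-\beta\ell})$ on some $H_{C'}$. Let $\mathcal H$ be the space of functions of positive order, modulo those of infinite order, completed for this filtration. Define $\mathcal H^\pm$ likewise, using $H_C^\pm$.

We use the Phragmén–Lindelöf principle in the following form, which follows from Carleman's estimate of harmonic measure [T, Chapter III]. Suppose a domain meets each large circle $|Z|=r$ in angular measure at most $\pi-c/\log r$. Then a holomorphic function of exponential type on it that is bounded on the boundary is bounded.

**Lemma 5.2.**

1. *The restrictions $\mathcal H\to\mathcal H^\pm$ preserve order.*
2. *Let $F(t)$ be $t^{1+\alpha}$ or $t\log(1+t)$. Let $g$ be smooth and bounded on $H_C$, with $\bar\partial g=O(e^{-cF(\ell)})$. Suppose $g=O(e^{-\beta\ell})$ on the real axis for every $\beta$. Then $g=O(e^{-c'F(\ell)})$ on some $H_{C'}$. If $g$ is holomorphic, then $g=0$.*

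*Proof.* Put $\tilde Z=Z(1-Ks^{-\gamma})$ and $\tilde\ell=\operatorname{Re}\tilde Z$, with $K$ large. Since
$$\operatorname{Re}(Zs^{-\gamma})=\sigma^{-\gamma}\ell+\gamma\sigma^{-1-\gamma}\tau\operatorname{Im}Z+o(\nu),$$
the region $\{\tilde\ell>t\}$ lies in $H_C$ for large $t$. Also $\tilde\ell\le\ell$ there, and $\tilde\ell\ge(1-\epsilon)\ell$ on $H_{C'}$ for large $C'$.

(1) Suppose $f=O(e^{-\beta\ell})$ on $H_C^\pm$. Apply Phragmén–Lindelöf to $fe^{\beta\tilde Z}$ on $\{\tilde\ell>t\}\setminus H_C^\pm$.

(2) Put $\beta=cF'(t)$. By convexity and Lemma 3.2, on $\{\tilde\ell>t\}$ the function $g$ is within $C|z|e^{-\beta(\tilde\ell-t)}$ of a holomorphic $g_t$. Now $xg_te^{\beta(\tilde Z-t)}$ is bounded on the real axis, and bounded on the boundary uniformly in $t$. Phragmén–Lindelöf on each half, followed by the maximum principle, bounds it uniformly. Take $t=\tilde\ell/2$. If $g$ is holomorphic, fix $t$ and let $\beta\to\infty$. ∎

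A function is *negligible* if it is $O(e^{-c\mu})$ on some $B_C^\pm$. Apply Lemma 3.2 to the lift of Definition 5.1, with $\psi=cZ$ and with $\psi=\mp icZ/s$. We obtain a real lift $y_0$ on $\{\ell>0\}$ and conjugate lifts $y_\pm$ on $B_C^\pm$. The functions $\Theta(y_0)$ and $y_\pm-y_0$ have positive order, and $\Theta(y_\pm)$ is negligible.

Let $\mathcal S$ and $\mathcal S^\pm$ be the sets of solutions of $\Phi=0$ in $y_0+\mathcal H$ and $y_0+\mathcal H^\pm$. For $y$ in these affine spaces and $u$ of positive order,
$$\operatorname{ord}\big(\Phi(y+u)-\Phi(y)-L_1u\big)\ge\operatorname{ord}u+\delta.\tag{5.2}$$
Here $\delta>0$ depends only on lower bounds for $\operatorname{ord}u$ and $\operatorname{ord}(y-y_0)$, because labels of positive depth multiply orders by some $q>1$. It does not matter whether $L_1$ is computed at $y_0$ or at $y_\pm$.

### 5.2. Extension from the edge

**Lemma 5.3.** *Let $u^\pm\in\mathcal H^\pm$ and $v\in\mathcal H$ satisfy $\operatorname{ord}(L_1u^\pm-v)>b'$, where $b'\notin\mathrm{Sing}$. Then some $u\in\mathcal H$ has $\operatorname{ord}(u-u^\pm)\ge b'$. Consequently the restrictions $r_\pm:\mathcal S\to\mathcal S^\pm$ are bijective.*

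*Proof.* We treat the lower edge. Choose $b\notin\mathrm{Sing}$, positive and smaller than $b'$ and the orders of $u^-$ and $v$. With $C$ large and $\ell'=\ell-2C\nu$, put
$$\psi_0=\tfrac b2\ell'-\epsilon\,\frac{\operatorname{Im}Z}{\sigma},\qquad\psi_1=2b'\ell'-K\,\frac{\operatorname{Im}Z}{\sigma^{1+\gamma}},$$
$$\phi_n=\max\big(b\ell',\ \min(b'\ell',\ \psi_0+n,\ \psi_1)\big).$$
Cut $u^-$ off between $\ell=\mu/3C$ and $\ell=\mu/2C$. For small $\epsilon$ this gives a $\phi_0$-solution on $H_C$, since $\phi_0=b\ell'$ where the cutoff differs from $1$.

On $\{\phi_0<\phi_\infty\}$ we have $\ell'\ge c\nu$. Hence $b\ell'$ and $b'\ell'$ are never both active on one of the discs of Section 4. So the relevant $\omega$ are convex combinations of
$$\beta,\qquad \tfrac b2+i\epsilon\sigma^{-1},\qquad 2b'+iK\sigma^{-1-\gamma},\qquad\text{with }\beta=b\text{ or }b',$$
up to an error $O(\sigma^{-1-\gamma})$ whose constant is independent of $K$. For large $K$, such a combination either lies near $\beta$ or has $\sigma^{-1-\gamma}\le\operatorname{Im}\omega\le2\epsilon/\sigma$. It is regular by Lemma 4.3(1).

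For large $C'$, we have $\phi_0=b'\ell'$ on $H_{C'}^-$ and $\phi_\infty=b'\ell'$ on $H_{C'}$. Proposition 4.2(1) and Lemma 3.2 give $u$.

The maps $r_\pm$ are injective by Lemma 5.2(1). Let $y^\pm\in\mathcal S^\pm$, and let $y\in y_0+\mathcal H$ approximate it. By (5.2), the first assertion applies to $y^\pm-y$ with $v=-\Phi(y)$. It raises the order of approximation by at least $\delta/2$. The limit is a preimage of $y^\pm$. ∎

### 5.3. Expansions on the edge

For $\beta>0$, let $\mathcal B_\beta^\pm$ consist of the holomorphic functions $f$ such that, for each $\delta>0$ and some $C$,
$$|f|\le\exp(-\beta\ell+\delta|\ell|+C\nu)\quad\text{on }B_C^\pm,$$
taken modulo negligible functions. These spaces are stable under differentiation and multiplication by bounded functions. Indices add under products, and composition with a position sends $\mathcal B^\pm_\beta$ to $\mathcal B^\pm_{q\beta}$.

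A nonzero $f\in\mathcal B_\beta^\pm$ has order exactly $\beta$. Indeed, if $\beta<\beta'<\operatorname{ord}f$, then $fe^{\beta'Z}$ is $O(e^{-c\mu})$ on both curves $\ell=\pm\epsilon\mu$. By Phragmén–Lindelöf this holds between them, so $f$ is negligible.

**Lemma 5.4.** *Let $u\in\mathcal H^\pm$ have order $\ge\beta$, and let $v\in\mathcal B_\beta^\pm$ satisfy $\operatorname{ord}(L_1u-v)>\beta$. Then some $f\in\mathcal B_\beta^\pm$ has $\operatorname{ord}(u-f)>\beta$. If $v=0$ and $\beta\notin\mathrm{Sing}$, then $f=0$.*

*Proof.* Take $\beta'>\beta$ so near $\beta$ that $(\beta,\beta']$ avoids $\mathrm{Sing}$ and $\operatorname{ord}(L_1u-v)>\beta'$. Cut $u$ off between $\ell=C\nu$ and $\ell=2C\nu$. This gives a $\phi_0$-solution of $L_1u=v$ on $B_C^\pm$, with $\phi_0=\beta'\ell-C'\nu$. The weights
$$\phi_n=\phi_0+\min\big(n,\ c(\epsilon\mu-|\ell|)_+\big)\tag{5.3}$$
are regular for small $c$. Proposition 4.2(1) and Lemma 3.2 give a holomorphic $f_{\beta'}$ with $L_1f_{\beta'}-v$ negligible. It is within $e^{-\beta'\ell+O(\nu)}$ of the cut-off function.

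For $\beta<\beta''<\beta'$, apply Proposition 4.2(2) to $f_{\beta'}-f_{\beta''}$. Use (5.3) with $\phi_0=\min(\beta'\ell,\beta''\ell)-C'\nu$. The difference is negligible. Letting $\beta''\to\beta$ shows that $f_{\beta'}\in\mathcal B_\beta^\pm$.

If $v=0$ and $\beta\notin\mathrm{Sing}$, apply the same argument to $f_{\beta'}$ itself, with $\beta''<\beta$. ∎

By (5.2) and Lemma 5.4, *the difference of two distinct solutions has order in $\mathrm{Sing}$.*

Let $\mathcal E\subset(0,\infty)$ be generated by $\mathrm{Sing}$ under addition and multiplication by the factors $q>1$ of the labels. It meets each bounded interval in a finite set. Every $y\in\mathcal S^\pm$ has a unique expansion
$$y=y_\pm+\sum_{\beta\in\mathcal E}f_\beta,\qquad f_\beta\in\mathcal B_\beta^\pm.\tag{5.4}$$
To see this, suppose a partial sum $y'$ has been found, and let $\beta=\operatorname{ord}(y-y')$. Taylor's formula at $y_\pm$ expands $\Phi(y')$ with indices in $\mathcal E$. By (5.2), its components below $\beta$ vanish. Lemma 5.4 then supplies $f_\beta$, and shows that $\beta\in\mathcal E$.

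### 5.4. A real solution

**Proposition 5.5.** *Some real $y_*\in\mathcal S$ satisfies $\Theta(y_*)=0$ in $\mathcal H$.*

*Proof.* Call $f^\pm\in\mathcal B_\beta^\pm$ *partners* if some $f\in\mathcal H$ has $\operatorname{ord}(f-f^\pm)>\beta$ on both edges. By Lemma 5.2(1), each determines the other. Partnership respects sums, products, derivatives, and the coefficients and compositions occurring in Taylor's formula at $y_\pm$.

Every component of (5.4) has a partner. Indeed, $L_1f_\beta$ is built from earlier components, so it has a partner by induction. Lemma 5.3 extends $f_\beta$ to the half-plane modulo higher order. Lemma 5.4 on the opposite edge then gives its partner.

Replacing $y_-$ by $y_+$, and every component by its partner, thus defines a bijection $m:\mathcal S^-\to\mathcal S^+$. It preserves the vanishing of each relation. Define the *Stokes map*
$$\mathfrak S=r_+^{-1}\circ m\circ r_-:\mathcal S\to\mathcal S.$$
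Restriction and partnership are linear and injective, so $\mathfrak S$ extends to an affine automorphism of the affine span of $\mathcal S$. Its linear part minus the identity strictly raises orders, by the definition of partners. These orders lie in $\mathcal E$.

Put $y=r_-^{-1}(y_-)$, which satisfies all relations in $\Theta$. The series
$$y(t)=\sum_{j\ge0}\binom tj(\mathfrak S-1)^jy$$
converges, is polynomial in $t$ modulo any given order, and equals $\mathfrak S^ty$ for integer $t$. So $\Theta(y(t))$ is polynomial modulo any given order and vanishes at the integers. Hence it vanishes for all $t$.

Complex conjugation conjugates $\mathfrak S$ to $\mathfrak S^{-1}$, and sends $y$ to $r_+^{-1}(y_+)=\mathfrak Sy$. So it sends $y(t)$ to $y(1-t)$, for integer $t$ and hence for real $t$. Take $y_*=y(1/2)$. ∎

### 5.5. The next level

**Proposition 5.6.** *If $Z=z^\kappa$ with $\kappa\in\mathbb Z$, then $z^\kappa s$ is reached. Otherwise $z^{\kappa(1+\alpha)}$ is reached, with $\alpha$ as in Lemma 4.3.*

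*Proof.* Let $F(t)=t\log(1+t)$ in the first case and $F(t)=t^{1+\alpha}$ in the second. Take $\beta>2\beta_0$, larger than every element of $\mathrm{Sing}$. A real representative of $y_*$ modulo higher order is a $\beta\ell$-solution on some $H_C$. Put
$$\phi_n=\beta\ell+\min\big(n,\ cF((\ell-2C\nu-\ell_0)_+)\big),$$
with $c$ small and $\ell_0$ large. These weights are regular by Lemma 4.3(2). By (5.1), they satisfy the hypotheses of Proposition 4.2(3). We obtain a real smooth lift $y$ with $|\bar\partial y|+|\Phi(y)|=O(e^{-c'F(\ell)})$ on some $H_{C'}$.

By Lemma 3.2, $y$ defines an element of $\mathcal S$. It agrees with $y_*$ beyond all orders in $\mathrm{Sing}$, so it equals $y_*$. Thus $\Theta(y)=O(e^{-\beta'\ell})$ for every $\beta'$. Lemma 5.2(2) gives $\Theta(y)=O(e^{-c''F(\ell)})$ on some $H_{C''}$.

In the second case, the region of Definition 5.1 for the new level lies in a narrower strip, on which $\ell\asymp|Z|$. In the first case, $\operatorname{Re}(Zs)=\sigma\ell-\tau\operatorname{Im}Z$. So on that region $\ell\ge c|Z|/\sigma\gg\nu$, and $F(\ell)\ge c(|Z|+\operatorname{Re}(Zs)_+)$. In both cases the required estimate follows. ∎

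## 6. Proofs of the main theorems

*Proof of Theorem C.* Apply Corollary 2.6 to the formal solution, and include the given equations in $\Theta$. By Proposition 5.6 and the last assertion of Lemma 4.3, finitely many steps reach a level $Z=z^\kappa$ with $\kappa$ as large as we wish.

Each label of depth zero has $h(s)-s\sim tx^j$ with $t>0$. Take $\kappa$ larger than all these $j$. On $H_C$ we then have $\operatorname{Re}(h(s)-s)\ge c|x|^j$ and $\ell\circ h-\ell\ge c|z|^{\kappa-j}$. Together with (5.1), this shows that for large $C$ every label maps $H_C$ into itself, at distance at least $|x|^{\kappa}$ from the boundary. Moreover $\ell\circ h-\ell\to\infty$.

Let $y$ be a real representative of $y_*$ modulo order $>\beta$, where $\beta$ exceeds every element of $\mathrm{Sing}$. For large $C$, the map
$$u\mapsto w(y+u,\xi)-y$$
is a contraction of the ball $|u|\le e^{-\beta\ell}$ of real holomorphic functions on $H_C$. Its fixed point gives a real lift solving $\Phi=0$ exactly.

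This lift represents $y_*$, since differences of distinct solutions have order in $\mathrm{Sing}$. So every relation in $\Theta$ has infinite order at it, and vanishes by Lemma 5.2(2). Finally, $H_C$ contains a half-strip around the real axis, which is a sector in the coordinate $x$. ∎

By Cauchy's estimates, the solutions restrict to germs on $[0,\epsilon)$ that are smooth up to $0$ and have the prescribed Taylor series.

*Proof of Theorem B.* Let $\hat\rho:\Gamma\to\widehat{\mathrm{Diff}}(\mathbb R,0)$ be given. Suppose first that it preserves orientation. Apply Theorem C to a finite presentation, on each half-line. The two lifts have the same Taylor series, so they glue to smooth germs.

Otherwise let $\Gamma^+$ be the orientation preserving subgroup. It has index two, so it is finitely presented. Lift it on the positive half-line. Choose $\gamma\notin\Gamma^+$ and a smooth germ with Taylor series $\hat\rho(\gamma)$. Use this germ to identify the negative half-line with the second copy in the induced action of $\Gamma$. Every element then acts on both sides with its prescribed Taylor series, and so defines a smooth germ. ∎

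*Proof of Theorem A.* Choose a tubular neighbourhood of $W$. By [BPW, Section 6], a formal foliation is a compatible system of flat connections on the bundles of jets of frames of the normal bundle. Let $\hat\rho:\pi_1(W)\to\widehat{\mathrm{Diff}}(\mathbb R,0)$ be its holonomy. Since $W$ is closed, Theorem B lifts $\hat\rho$ to a representation $\rho$ by smooth germs.

Suspension [Ha] gives a germ of foliation that has $W$ as a leaf, has holonomy $\rho$, and is transverse to the fibres of a tubular neighbourhood. Its Taylor expansion has holonomy $\hat\rho$. Parallel transport therefore gives a fibre preserving formal diffeomorphism carrying the given formal foliation to this expansion. By Borel's theorem with parameters, it is the Taylor expansion of a germ of diffeomorphism along $W$. Pulling the foliation back by this germ proves the first assertion.

If the holonomy of a $k$-th order foliation lifts to $\widehat{\mathrm{Diff}}(\mathbb R,0)$, the same argument, with $k$-jets in the comparison, realizes it. Conversely, the Taylor expansion of the holonomy of a realizing foliation is such a lift. ∎

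## References

- [BF] B. L. J. Braaksma and B. F. Faber, *Multisummability for some classes of difference equations*, Ann. Inst. Fourier 46 (1996), 183–217.
- [BPW] F. Bischoff, Á. del Pino and A. Witte, *$b^k$-algebroids and the variety of foliation jets*, arXiv:2508.20241.
- [CCGS] S. Cantat, D. Cerveau, V. Guirardel and J. Souto, *Surface groups in the group of germs of analytic diffeomorphisms in one variable*, arXiv:1909.01581.
- [CG] D. Cerveau and D. Garba Belko, *Théorèmes de Borel avec contraintes*, arXiv:1710.09322.
- [E1] J. Écalle, *Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac*, Hermann, 1992.
- [E2] J. Écalle, *The natural growth scale*, Université Paris-Sud, Orsay.
- [EV] J. Écalle and B. Vallet, *Intertwined mappings*, Ann. Fac. Sci. Toulouse (6) 13 (2004), 291–376.
- [FL] S.-R. Fischer and C. Laurent-Gengoux, *A classification of neighborhoods around leaves of a singular foliation*, arXiv:2401.05966.
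- [Ha] A. Haefliger, *Variétés feuilletées*, Ann. Scuola Norm. Sup. Pisa 16 (1962), 367–397.
- [Hi] G. Higman, *Ordering by divisibility in abstract algebras*, Proc. London Math. Soc. (3) 2 (1952), 326–336.
- [Hu] I. Hughes, *Division rings of fractions for group rings*, Comm. Pure Appl. Math. 23 (1970), 181–188.
- [I] G. K. Immink, *Accelero-summation of the formal solutions of nonlinear difference equations*, Ann. Inst. Fourier 61 (2011), 1–51.
- [KS] M. Kashiwara and P. Schapira, *Sheaves on manifolds*, Springer, 1990.
- [MR] B. Malgrange and J.-P. Ramis, *Fonctions multisommables*, Ann. Inst. Fourier 42 (1992), 353–368.
- [N] B. H. Neumann, *On ordered division rings*, Trans. Amer. Math. Soc. 66 (1949), 202–252.
- [T] M. Tsuji, *Potential theory in modern function theory*, Maruzen, 1959.
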